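# Stochastic wave equations with multiplicative fractional noise, down to the critical roughness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quer-Sardanyons and Tindel solved the one-dimensional wave equation with nonlinear multiplicative fractional noise when the Hurst indices $H_0$ (time) and $H_1$ (space) both exceed $1/2$. We solve it, after one renormalisation, whenever $H_0+H_1>3/4$. For a fractional sheet aligned with the characteristics, we solve it without renormalisation when both indices exceed $1/4$. Both thresholds are sharp. Solutions are local in time for arbitrary smooth coefficients and global for affine ones. The proof applies Itô's formula in the frequency scale to all derivatives of the solution map, and closes the resulting hierarchy by cutting trees in half.

## 1. Introduction

We study the system
$$
(\partial_t^2-\partial_x^2)u=f(u)+\sum_{i=1}^k\sigma_i(u)\,\xi^i,\qquad u(t,x)\in\mathbb R^d,\quad t\ge0,\ x\in\mathbb R. \tag{1}
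$$
We use null coordinates $z=(a,b)=(x-t,x+t)$ and write frequencies as $\omega\cdot z=\omega_0t+\omega_1x=\omega_-a+\omega_+b$. The initial data are those of a deterministic free wave $v=v_-(a)+v_+(b)$ with $v_\pm\in C^{1/4}_{\rm loc}$.

The $\xi^i$ are independent centred stationary Gaussian noises with covariance $\int e^{i\omega\cdot z}S(\omega)\,d\omega$. Up to a positive constant,
$$
\text{(A)}\quad S=|\omega_0|^{1-2H_0}|\omega_1|^{1-2H_1},\qquad\text{or}\qquad\text{(B)}\quad S=|\omega_-|^{1-2H_-}|\omega_+|^{1-2H_+},
$$
with all indices in $(0,1)$. Thus $\xi^i$ is the mixed derivative of a fractional Brownian sheet, in $(t,x)$ in case (A) and in $(a,b)$ in case (B). Indices $(\frac12,\frac12)$ give space-time white noise.

### Previous results

* **Young integration.** Quer-Sardanyons and Tindel [QT] solved (1) globally for bounded $\sigma$, in cases (A) and (B), when both indices exceed $1/2$. They proposed the extension to rougher noise.
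* **Itô integration.** White noise is classical [Wa]. The case $H_0=1/2$, $H_1\in(1/4,1/2)$ was solved for affine $\sigma$ in [BJQ] and for nonlinear $\sigma$ in [LHW].
* **Linear $\sigma$.** Skorohod, Young and Stratonovich solutions are constructed in [CDST, Ch1, Ch2]. Chapouto, Li and Oh [CLO] proved pathwise local well-posedness for noise that is white or smoother in time. In one dimension they reach almost, but not quite, space-time white noise.
* **Rough sheets.** Chouk and Gubinelli [CG] built planar integrals and a change-of-variables formula for exponents above $1/3$. Hakiki and Tindel [HT] simplified this when one exponent exceeds $1/2$. These theories do not solve (1).

To my knowledge, (1) with general nonlinear $\sigma$ had not been solved for any of these noises outside the reach of Young or Itô integration. The corresponding results for ordinary differential equations ($H>1/4$) and for the heat equation with white noise are due to Coutin and Qian [CQ] and to Hairer and Pardoux [HP].

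### New results

Let $\rho$ be a real Schwartz function of integral one. In case (B), assume that $|\hat\rho|$ is even in each of $\omega_-,\omega_+$; any radial $\rho$ qualifies. Let $\xi_\varepsilon=\rho_\varepsilon*\xi$ be the mollification at scale $\varepsilon$, let $C_\varepsilon$ be the covariance function of a component, and put
$$
c_\varepsilon=-\frac1{16}\iint C_\varepsilon(a,b)\operatorname{sgn}(ab)\,(1-|a|)_+(1-|b|)_+\,da\,db .
$$
In case (B), $c_\varepsilon=0$ by symmetry. Let $u_\varepsilon$ solve
$$
(\partial_t^2-\partial_x^2)u_\varepsilon=f(u_\varepsilon)+\sum_i\sigma_i(u_\varepsilon)\xi^i_\varepsilon-c_\varepsilon\sum_i(D\sigma_i\,\sigma_i)(u_\varepsilon) \tag{2}
$$
with the given data. Norms of $u_\varepsilon$ are set to $+\infty$ on sets where it blows up.

**Theorem 1.** *Assume $H_0+H_1>3/4$ in case (A), or $\min(H_-,H_+)>1/4$ in case (B). Let $f,\sigma_i$ be smooth, $0<\alpha<1/4$ and $L>0$.*

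*(i) There are a $\xi$-measurable time $T>0$, with all negative moments finite, and a $\xi$-measurable function $u$ such that*
$$
\|u_\varepsilon-u\|_{C^\alpha([0,T]\times[-L,L])}\to0\quad\text{in probability as }\varepsilon\to0 .
$$
*Neither $T$ nor $u$ depends on $\rho$. The limit is unchanged if $c_\varepsilon$ is altered by a deterministic $o(1)$, or if $v_\pm$ are replaced by deterministic functions converging to them in $C^{1/4}_{\rm loc}$.*

*(ii) If $f$ and the $\sigma_i$ are affine, the same holds for every deterministic $T$.*

**Theorem 2 (sharpness).** *Assume $H_0+H_1\le3/4$ in case (A), or $\min(H_-,H_+)\le1/4$ in case (B). Consider the affine system*
$$
(\partial_t^2-\partial_x^2)u^1_\varepsilon=\xi^1_\varepsilon,\qquad(\partial_t^2-\partial_x^2)u^2_\varepsilon=u^1_\varepsilon\xi^2_\varepsilon
$$
*with zero data. For every nonzero, nonnegative $\varphi\in C_c^\infty(\{t>0\})$ and all $\xi^1$-measurable random variables $y_\varepsilon$,*
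$$
\big|\langle u^2_\varepsilon,(\partial_t^2-\partial_x^2)\varphi\rangle-y_\varepsilon\big|\to\infty\quad\text{in probability.}
$$

Here the counterterm in (2) vanishes. The solutions diverge as distributions on every open set, and no counterterm depending on $u^1_\varepsilon$ in the second equation repairs this.

Section 9 identifies the limit for white noise with a Walsh solution. The results have three limitations: Theorem 1(i) is local in time, it does not provide a deterministic solution map on a space of rough sheets, and sharpness is proved within the class of systems.

### Method

We reveal the noise from low to high frequencies, as a martingale in the logarithmic frequency $\lambda$. Let $K_n$ be the kernel of the $n$-th derivative of the classical solution with respect to its inputs. Itô's formula expresses $dK_n$ through $K_{n+1}$ and $K_{n+2}$, with a gain $e^{-\kappa\lambda}$ for each step in $n$.

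This infinite hierarchy closes for the following reason. If $K_0,\dots,K_m$ are bounded, then all kernels up to order $2m-1$ are $O(e^{4\lambda})$, and *the exponent does not depend on $m$*. For large $m$, the gains collected in descending from order $2m-1$ to order $m$ outweigh this loss.

Scale martingales are used in field theory by Barashkov and Gubinelli [BG], and hierarchies of flow equations are used for parabolic equations by Duch [Du], following Polchinski. The use of null coordinates follows [QT]. The divergence in Theorem 2 is of the type found in [CQ, De].

## 2. The noise as a martingale

Through Section 7 we assume the hypotheses of Theorem 1.

Let $\psi_0\in C_c^\infty(\mathbb R^2)$ be radial, nonincreasing and equal to $1$ near $0$, and put $\psi=-\omega\cdot\nabla\psi_0\ge0$. Set $\psi_\lambda=\psi_0$ for $0\le\lambda\le1$. For $\lambda>1$ set $\psi_\lambda=\psi(r\,\cdot)$, where $r=e^{1-\lambda}$. Then $\int_0^\infty\psi_\lambda\,d\lambda=1$.

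Fix a cylindrical Wiener process $W$ on $L^2(\mathbb R^2;\mathbb R^k)$. For $\varepsilon\in[0,1]$, let $X_\lambda$ be the integral over $[0,\lambda]$ of the Fourier multipliers $(S\psi_\mu)^{1/2}\hat\rho(\varepsilon\,\cdot)$ against $dW_\mu$. We normalise it so that each component of $dX_\lambda$ has covariance $Q_\lambda(z-z')\,d\lambda$, where
$$
Q_\lambda(z)=\int e^{i\omega\cdot z}S(\omega)\psi_\lambda(\omega)|\hat\rho(\varepsilon\omega)|^2\,d\omega .
$$
On bounded sets, $X$ is a continuous $L^2$-valued martingale. For $\varepsilon=0$, the distribution $X_\infty$ has the law of $\xi$, and we take it to be $\xi$. Then $X_\infty=\xi_\varepsilon$ for $\varepsilon>0$. Define
$$
P_\lambda(a,b)=\int_0^a\!\!\int_0^bQ_\lambda,\qquad\dot\gamma_\lambda=-\frac14\int_{[-1,1]^2}P_\lambda,\qquad\gamma_\lambda=\int_0^\lambda\dot\gamma_\mu\,d\mu .
$$
For $\varepsilon>0$ we have $\gamma_\infty=4c_\varepsilon$. Uniformly in $\varepsilon$,
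$$
|\dot\gamma_\lambda|\le Q_\lambda(0)\le Ce^{4\lambda}. \tag{3}
$$

Let $\delta_1,\delta_2$ be the finite differences in $a,b$ with steps $s_1,s_2$. For $A\subset\{1,2\}$ write $\delta_A=\prod_{i\in A}\delta_i$ and $|s_A|=\prod_{i\in A}|s_i|$, and set
$$
\|\varphi\|_\nu=\max_A\ \sup_s\ |s_A|^{-\nu}\|\delta_A\varphi\|_{L^1(\mathbb R^2)} .
$$
The thresholds enter only through the next lemma.

**Lemma 3.** *There are $\nu\in(1/2,1)$ and $\kappa>0$, depending only on the Hurst indices, such that for each $\vartheta\in C_c^\infty(\mathbb R^2)$, uniformly in $\varepsilon\in[0,1]$,*
$$
\|\vartheta\,(P_\lambda+\dot\gamma_\lambda)\|_\nu\le Ce^{-4\kappa\lambda}.
$$

*Proof.* For $\lambda\le1$, $P_\lambda$ is smooth with uniform local bounds. Let $\lambda>1$. By the Leibniz rule it suffices to find a constant $c=c(\lambda,\varepsilon)$ such that, on each compact set,
$$
\|\delta_A(P_\lambda-c)\|_{L^1}\le Cr^{4\kappa}|s_A|^\nu\qquad(|s_1|,|s_2|\le1). \tag{4}
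$$
Indeed, the case $A=\emptyset$ then gives $|c+\dot\gamma_\lambda|\le Cr^{4\kappa}$. The function $\Psi=\psi\,|\hat\rho(\varepsilon\,\cdot/r)|^2$ is even, supported in a fixed annulus, and bounded in every $C^N$ uniformly in $\varepsilon$ and $r$.

*Case (A).* Put $h=H_0+H_1$ and $\beta=\max(2H_0-1,2H_1-1,1/4)$. Since $2h-1>1/2$ and $2h-\beta>1$, we can choose $\nu\in(1/2,1)$ with
$$
\nu<2h-1,\qquad2\nu<2h-\beta .
$$
By scaling, $P_\lambda(z)=r^{2h-2}\bar P(z/r)$, where $\bar P=\int_0^a\int_0^b\bar Q$ and $\bar Q$ has spectral density $S\Psi$. After an even partition of unity, we may assume that the support of $\Psi$ meets just one of the four lines $\omega_0=0$, $\omega_1=0$, $\omega_\pm=0$.

Suppose it meets $\omega_0=0$; the line $\omega_1=0$ is symmetric. Dividing the symbol by $\omega_-\omega_+$, write $\bar Q=\partial_a\partial_b\Pi$. The Fourier transform of $\Pi$ is $|\omega_0|^{1-2H_0}$ times a test function. Hence $\Pi$ and its derivatives are $O(\langle t\rangle^{2H_0-2}\langle x\rangle^{-N})$ for every $N$, and have $L^1$ norm $O(r^{-\beta})$ on balls of radius $C/r$. Now
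$$
\bar P=\Pi(a,b)-\Pi(a,0)-\Pi(0,b)+\Pi(0,0).
$$
The first term contributes to (4) at most
$$
Cr^{2h-\beta}\prod_{i\in A}\min(1,|s_i|/r)\le Cr^{2h-\beta-2\nu}|s_A|^\nu .
$$
The next two are Schwartz functions of one variable, since $|t|=|x|$ on the null axes. Any such function contributes at most $Cr^{2h-1-\nu}|s_A|^\nu$. The last term is constant.

Suppose the support meets $\omega_+=0$; the line $\omega_-=0$ is symmetric. Then $\bar Q=\partial_a\Sigma$ with $\Sigma$ an odd Schwartz function, and
$$
\bar P=\int_0^b\Sigma(a,b')\,db'-\int_0^b\Sigma(0,b')\,db' .
$$
As $\Sigma(0,\cdot)$ is odd, the second term is a constant plus a Schwartz function of $b$. The first term and its $a$-derivative decay rapidly in $a$, uniformly in $b$, and its $b$-derivative is Schwartz. Its contribution is therefore at most $Cr^{2h-1}$, multiplied by $\min(1,|s_1|/r)$ if $1\in A$ and by $|s_2|$ if $2\in A$. This proves (4).

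*Case (B).* Choose $1/2<\nu<\nu'<\min(2H_-,2H_+,1)$. Put $\pi_\pm(y)=\operatorname{sgn}(y)|y|^{2H_\pm-1}$ and $\pi=\pi_-\otimes\pi_+$. The covariance of $\xi^i$ is a multiple of $\partial_a\partial_b\pi$. The inverse Fourier transform $\check\Psi$ is even in each variable and has integral zero. Convolving $\pi$ with a rescaling of $\check\Psi$ gives a function that is odd in each variable, so it vanishes on both axes. Therefore
$$
P_\lambda=\mathrm{const}\int\big(\pi(\cdot-ry)-\pi\big)\check\Psi(y)\,dy .
$$
For $M\ge1$, a difference of $\pi_\pm$ with step $|s|\le M$ has $L^1([-M,M])$ norm at most $CM^2|s|^{\nu'}$. Telescope in the two factors of $\pi$ and use $\min(|s|,|y|)^{\nu'}\le|s|^\nu|y|^{\nu'-\nu}$. On compact sets this gives
$$
\|\delta_A(\pi(\cdot-y)-\pi)\|_{L^1}\le C\langle y\rangle^5|y|^{\nu'-\nu}|s_A|^\nu .
$$
So (4) holds with $c=0$ and $4\kappa=\nu'-\nu$. ∎

## 3. Function spaces

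Increasing $\alpha$ if necessary, fix $\alpha$ and $p\ge2$ with
$$
\alpha<\tfrac14,\qquad2\alpha+\nu>1,\qquad(\tfrac14-\alpha)p>1. \tag{5}
$$

For a function on $[0,1]$, let $\varphi(I)$ denote its increment over the interval $I$. We also allow a symbol $I=\mathbf0$, with $\varphi(\mathbf0)=\varphi(0)$ and $|\mathbf0|=1$. In $N$ variables, $\varphi(I_1,\dots,I_N)$ is the iterated increment. Let $E_N$ be the Banach space of continuous functions on $[0,1]^N$ with
$$
\|\varphi\|^p=\sum_{I_1,\dots,I_N}|\varphi(I_1,\dots,I_N)|^p\prod_j|I_j|^{-\alpha p}<\infty ,
$$
where each $I_j$ is a dyadic interval or $\mathbf0$. Let $C^\beta_{\rm mix}$ be defined by the supremum of $|\varphi(I_1,\dots,I_N)|\prod_j|I_j|^{-\beta}$, with each $I_j$ an arbitrary interval or $\mathbf 0$. We use four facts.

**(E1)** $C^{1/4}_{\rm mix}\subset E_N\subset C^\alpha_{\rm mix}$, continuously. The first inclusion follows from (5). For the second, split each interval into dyadic intervals, at most two of each length.

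**(E2)** Let a linear map $E_N\to E_{N'}$ be bounded, and also continuous for the supremum norms. Acting on $N$ of $N+M$ variables, it maps $E_{N+M}$ to $E_{N'+M}$ with the same bound. Indeed,
$$
\|\varphi\|^p=\sum_{I_1,\dots,I_M}\|\varphi(\cdot,I_1,\dots,I_M)\|_{E_N}^p\prod_j|I_j|^{-\alpha p}.
$$
The same argument applies to a random map $\mathcal J$ satisfying $\mathbb E\|\mathcal J\varphi\|^p\le C\|\varphi\|^p$ for deterministic $\varphi$.

**(E3)** Tensor products, freezing a variable and identifying two variables are bounded operations. Hence so are pointwise products. For identification, (E2) reduces us to two variables. The increment of $s\mapsto\varphi(s,s)$ over $I$ is at most
$$
\|\varphi(I,\cdot)\|_\infty+\|\varphi(\cdot,I)\|_\infty\le C\big(\|\varphi(I,\cdot)\|_{E_1}+\|\varphi(\cdot,I)\|_{E_1}\big),
$$
and we sum over $I$.

**(E4)** Composition with a smooth function $F$ is bounded and Lipschitz on bounded subsets of $E_2$. Boundedness follows from
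$$
|F(\varphi)(I,J)|\le C|\varphi(I,J)|+C\|\varphi(I,\cdot)\|_\infty\|\varphi(\cdot,J)\|_\infty .
$$
The Lipschitz bound then follows from (E3) and the mean value formula.

A *cell* is the intersection of $\{a<b\}$ with an open axis-parallel square of side $\ell\le1$ contained in $[0,1]^2$. Put
$$
g=\ell^{1/2-2\alpha}.
$$
Unless stated otherwise, constants are independent of $\ell$, of the cells and of $\varepsilon$.

Let each point $z_j=(a_j,b_j)$, $0\le j\le n$, range over a cell, any two of these cells being equal or disjoint. A *chamber* is a set of configurations with a prescribed strict order of the $a_j$ and a prescribed strict order of the $b_j$. Let $\mathcal K_n$ consist of the functions whose restriction to each chamber extends to an element of $E_{2n+2}$. Its norm is the $\ell^p$ sum, over chambers and vector components, of the infimum of the norms of the extensions.

By (E3), a product of such functions of subsets of the points belongs to $\mathcal K_n$, with norm at most a constant times the product of the norms.

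**Lemma 4.** *If the last point $w$ ranges over the cell $\Delta$, then*
$$
\Big\|\int_\Delta K(\cdot,w)\eta(w)\,dw\Big\|_{\mathcal K_n}\le C\|\eta\|_{L^2(\Delta)}\|K\|_{\mathcal K_{n+1}} .
$$

*Proof.* For $\varphi\in E_2$ define
$$
\mathcal J_\eta\varphi(y)=\int_{([0,y_1]\times[0,y_2])\cap\Delta}\varphi\,\eta .
$$
Its increment over a rectangle $R$ is at most $\|\varphi\|_\infty\|\eta\|_2|R|^{1/2}$. By (E1), $\mathcal J_\eta$ has norm at most $C\|\eta\|_2$ on $E_2$.

Fix a chamber of $z_0,\dots,z_n$. The lines $a=a_j$ and $b=b_j$ cut the unit square into $(n+2)^2$ rectangles. When $w$ lies in a given one of them, the enlarged configuration lies in a single chamber, on which we choose an extension of $K$. The integral over that rectangle is obtained by applying $\mathcal J_\eta$ in $w$ and taking the alternating sum over the four corners $y$. Each coordinate of a corner is $0$, $1$, or a coordinate of some $z_j$. Now apply (E2) and (E3). ∎

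## 4. Derivatives of the solution map

Fix a cell $\Delta$. Write $w\prec z$ if $a_z<a_w$ and $b_w<b_z$, that is, if $w$ lies in the backward light cone of $z$. Consider the following finite family of vector fields $F_\iota$:
$$
F_i=\tfrac14\sigma_i\ \ (1\le i\le k),\qquad F_\circ=\sum_{i=1}^kDF_i\,F_i,\qquad F_{\rm dr}=\tfrac14f,
$$
together with the constant fields $e_1,\dots,e_d$. Assume that all their derivatives of positive order are bounded. For $\eta=(\eta^\iota)\in L^2(\Delta)$ and $v\in\mathcal K_0$, consider
$$
u(z)=v(z)+\sum_\iota\int_{y\in\Delta,\ y\prec z}F_\iota(u(y))\,\eta^\iota(y)\,dy, \tag{6}
$$
where $dy$ is Lebesgue measure in null coordinates. On the triangle $\{0<a<b<\ell\}$, this is the Duhamel form of (2) when $\eta^i=\xi^i_\varepsilon$, $\eta^\circ=-4c_\varepsilon$, $\eta^{\rm dr}=1$ and the remaining inputs vanish.

Picard iteration gives a unique continuous solution, because the points of a causal chain are ordered in time. With $V=\sum_\iota\eta^\iota DF_\iota(u)$, the linearised equation has Green function
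$$
G(z,w)=\mathbf1_{w\prec z}\,\mathrm{Id}+\sum_{j\ge1}\int_{w\prec y_j\prec\dots\prec y_1\prec z}V(y_1)\cdots V(y_j)\,dy .
$$
The $j$-th term is bounded by $\|V\|_{L^1}^j/j!$. Thus $G$ is $\mathbf1_{w\prec z}$ times a continuous function that equals $\mathrm{Id}$ at $z=w$.

By the implicit function theorem and this series, $u$ and $G$ depend smoothly on $(v,\eta)$ in the supremum norm. Their derivatives in a direction $\eta'$ are
$$
u'(z)=\sum_\iota\int G(z,y)F_\iota(u(y))\eta'^\iota(y)\,dy,\qquad G'(z,w)=\int G(z,y)V'(y)G(y,w)\,dy, \tag{7}
$$
where $V'=\sum_\iota\big(\eta'^\iota DF_\iota(u)+\eta^\iota D^2F_\iota(u)[u',\cdot]\big)$.

An *$n$-tree* is a rooted tree in which $n$ distinct vertices carry the labels $1,\dots,n$, and every unlabelled vertex has at least two children. There are finitely many $n$-trees. Give each vertex $\mathsf v$ a position $y_{\mathsf v}$ and an index $\iota_{\mathsf v}$. If its children are $\mathsf v_1,\dots,\mathsf v_l$, set recursively
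$$
Y_{\mathsf v}=D^lF_{\iota_{\mathsf v}}(u(y_{\mathsf v}))\big[G(y_{\mathsf v},y_{\mathsf v_1})Y_{\mathsf v_1},\dots,G(y_{\mathsf v},y_{\mathsf v_l})Y_{\mathsf v_l}\big].
$$
The *amplitude* of the tree is obtained from $G(z,y_{\rm root})Y_{\rm root}$ as follows. At the vertex labelled $j$, fix the position $z_j$ and the index $\iota_j$. At each unlabelled vertex, multiply by $\eta^{\iota_{\mathsf v}}(y_{\mathsf v})$, sum over the index and integrate over the position.

Let $K_n^{\iota_1\dots\iota_n}(z;z_1,\dots,z_n)$ be the sum of the amplitudes of all $n$-trees. Let $K_n$ be the collection of these components, and put $K_0=u$. A label carrying a constant field contributes only when it is a leaf. In particular, the columns of $G$ are components of $K_1$.

**Lemma 5.** *The map $(v,\eta)\mapsto K_n\in\mathcal K_n$ is continuous and bounded on bounded sets. At each configuration in a chamber, $K_n$ is a smooth function of $\eta$, with derivative*
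$$
K_n'=\sum_\iota\int K_{n+1}^{\dots\iota}(\cdot,w)\,\eta'^\iota(w)\,dw .
$$

*Proof.* The function $u-v$ is a primitive in both variables of an $L^2$ function, so it lies in $C^{1/2}_{\rm mix}$. On $\{w\prec z\}$, the term $j=1$ of $G$ is a rectangular increment of a primitive of $V$. The terms $j\ge2$ sum to
$$
\iint_{y\prec z,\ w\prec y'}V(y)G(y,y')V(y')\,dy\,dy',
$$
which is a primitive in all four variables of an $L^2$ function. This proves the first assertion for $u$ and $G$. For the amplitudes it follows from (E3), (E4) and Lemma 4.

By (7), differentiating an amplitude does one of four things:

1. It gives the new label to an unlabelled vertex.
2. It inserts a vertex with the new label into an edge.
3. It attaches a leaf with the new label to an existing vertex.
4. It inserts into an edge an unlabelled vertex carrying such a leaf.

Here the factor $G(z,y_{\rm root})$ counts as an edge. Each $(n+1)$-tree arises exactly once. It arises by operation 1 if the vertex $n+1$ has at least two children, and by operation 2 if it has one. If that vertex is a leaf, the tree arises by operation 4 when its parent is unlabelled with exactly two children, and by operation 3 otherwise. ∎

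**Lemma 6 (doubling).** *If $\|K_n\|\le B$ for $0\le n\le m$, then*
$$
\|K_n\|\le C(m,B)\,(1+\|\eta\|_{L^2})\qquad\text{for }n\le2m-1 .
$$

*Proof.* Let $2\le n\le2m-1$. In an $n$-tree, the vertices whose subtrees contain more than $n/2$ labels form a path starting at the root. Let $\mathsf v$ be its last vertex. The label sets $A_1,\dots,A_l$ of the subtrees of the children of $\mathsf v$ each have at most $n/2$ elements. The set $A_0$ of labels outside the subtree of $\mathsf v$ has at most $(n-1)/2\le m-1$ elements.

Group the trees according to $A_0$, the family $\{A_1,\dots,A_l\}$, and the label of $\mathsf v$, if any. Within a group, the subtrees on $A_1,\dots,A_l$ are arbitrary. Replacing the subtree of $\mathsf v$ by a leaf with a new label $*$ gives an arbitrary tree on $A_0\cup\{*\}$ in which $*$ is a leaf. These are exactly the trees that contribute when $*$ carries a constant field.

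So, for fixed position $y$ and index $\iota$ of $\mathsf v$, the group sums to
$$
\sum_{j=1}^dK_{|A_0|+1}^{\dots e_j}(z;z_{A_0},y)\ \Big(D^lF_\iota(u(y))\big[K_{|A_1|}(y;z_{A_1}),\dots,K_{|A_l|}(y;z_{A_l})\big]\Big)_j .
$$
Every kernel here has order at most $m$, so this expression has norm at most $C(m,B)$. If $\mathsf v$ is labelled, then $y$ is one of the external points and we are done. Otherwise we integrate once against $\eta^\iota(y)$ and apply Lemma 4. ∎

For an open quadrant $U$ of the $(a,b)$ plane, let $\operatorname{sg}U$ be the sign of $ab$ on $U$. It is $-1$ on the two timelike quadrants. For $K\in\mathcal K_{n+2}$, define its jump across the light cone in the last two points by
$$
[K](\cdot,w)=\sum_U\operatorname{sg}U\lim_{w'\to w,\ w-w'\in U}K(\cdot,w,w').
$$
The jump is zero by convention if $w$ and $w'$ range over disjoint cells.

**Lemma 7.** $\displaystyle\sum_{i=1}^k[K_{n+2}^{\dots ii}]=-2K_{n+1}^{\dots\circ}$.

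*Proof.* Take $w$ off the null lines through the other external points. If the last two labels are not adjacent in a tree, dominated convergence shows that its amplitude has the same limit from all four quadrants. Such a tree contributes nothing.

If the vertex at $w'$ is a child of the vertex at $w$, the amplitude contains $G(w,w')$. This tends to $\mathrm{Id}$ in one timelike quadrant and vanishes in the other three. Contract this edge, and sum over the ways of distributing the children of the merged vertex between the two original vertices. By the Leibniz rule, the merged vertex carries $D^l(DF_i\,F_i)$, where $l$ is its number of children. Summing over $i$ and over trees gives $-K_{n+1}^{\dots\circ}$. The trees with the roles of $w$ and $w'$ reversed give the same amount. ∎

## 5. Integration against one scale of the noise

For each quadrant $U$ define the measure
$$
\Theta_U=\mathbf1_UQ_\lambda+(\operatorname{sg}U)\,\dot\gamma_\lambda\,\delta_0=\partial_a\partial_b\big[\mathbf1_U(P_\lambda+\dot\gamma_\lambda)\big],
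$$
where $\delta_0$ is the Dirac mass. The second equality holds because $P_\lambda$ vanishes on both axes. Note that $\sum_U\Theta_U=Q_\lambda$.

**Lemma 8.** *Let $R,R'\subset[0,1]^2$ be rectangles, $\Delta,\Delta'$ cells and $\varphi\in E_4$. Put $\theta=\mathbf1_{R\cap\Delta}$, $\theta'=\mathbf1_{R'\cap\Delta'}$ and*
$$
Z(y)=\int\theta(w)\,\theta'(w-y)\,\varphi(w,w-y)\,dw .
$$
*Then*
$$
\Big|\int Z\,d\Theta_U\Big|\le Ce^{-4\kappa\lambda}M,\qquad\text{where }M=g^2|R|^{1/4}|R'|^{1/4}\|\varphi\| .
$$

*Proof.* *Step 1: the indicators.* We claim that
$$
\|\delta_A\theta\|_{L^2}\le Cg\,|R|^{1/4}|s_A|^\alpha . \tag{8}
$$
Up to null sets, $R\cap\Delta$ is a disjoint union of at most eight rectangles and one triangle $\{a<b:\ a,b\in I\}$. For an interval $I$,
$$
\|\mathbf1_I(\cdot+s)-\mathbf1_I\|_2^2\le2|s|^{2\alpha}|I|^{1-2\alpha}.
$$
For the indicator of the triangle, the squared $L^2$ norm of its difference $\delta_A$ is at most
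$$
C|I|\min\big(|I|,\min_{i\in A}|s_i|\big)\le C|s_A|^{2\alpha}|I|^{2-4\alpha},
$$
since $4\alpha<1$. Thus a piece of area $\mathsf a$ contributes at most $C|s_A|^\alpha\mathsf a^{1/2-\alpha}$. As $\mathsf a\le\min(|R|,\ell^2)$, (8) follows.

*Step 2: regularity of $Z$.* The function $Z$ is continuous and supported in $[-1,1]^2$. Extend $\varphi$ to $\mathbb R^4$ by projecting each coordinate onto $[0,1]$, and put $\Phi(w,w')=\theta(w)\theta'(w')\varphi(w,w')$. By (E1) and the Leibniz rule,
$$
|\delta_A^w\delta_A^{w'}\Phi|\le C\|\varphi\|\,m_A(w)\,m_A'(w'),\qquad m_A=\sum_{A'\subset A}|s_{A\setminus A'}|^\alpha|\delta_{A'}\theta|,
$$
with $m_A'$ defined in the same way from $\theta'$.

Taking the same difference, with step vector $s$, in both $w$ and $w'$ and then integrating over $w'=w-y$ produces $2Z(y)-Z(y+s)-Z(y-s)$. Hence, by Cauchy–Schwarz and (8), the iterated symmetric second difference of $Z$ in the directions of $A$ is at most $CM|s_A|^{2\alpha}$.

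Take even Littlewood–Paley kernels $\phi_j$ on $\mathbb R$, $j\ge0$, with $\sum\hat\phi_j^2=1$, and put $\phi_{jl}=\phi_j\otimes\phi_l$. For $j\ge1$, $\phi_j$ is even with mean zero, so convolution with it is an integral of symmetric second differences. Therefore
$$
\|\phi_{jl}*Z\|_\infty\le CM\,2^{-2\alpha(j+l)}. \tag{9}
$$

*Step 3: regularity of $\Theta_U$.* Multiplication by $\mathbf1_U$ is bounded for $\|\cdot\|_\nu$. To see this, let $\chi$ be an integrable Banach-valued function on $\mathbb R$ with $\|\chi(\cdot+s)-\chi\|_1\le|s|^\nu$. The quantity $J(s)=\int_0^s\|\chi\|$ satisfies $2J(s)\le J(2s)+s^\nu$ for $s>0$. Since $\nu<1$, iteration gives $J(s)\le Cs^\nu$. This bounds the boundary term in the differences of $\mathbf1_{(0,\infty)}\chi$, and the negative half-line is symmetric. Apply this in each variable in turn, with values in $L^1(\mathbb R)$, both to the function and to its difference in the other variable.

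Take $\vartheta\in C_c^\infty$ equal to $1$ near $[-1,1]^2$, and put $\Pi=\mathbf1_U\vartheta(P_\lambda+\dot\gamma_\lambda)$. By Lemma 3, $\|\Pi\|_\nu\le Ce^{-4\kappa\lambda}$. The finite measure $\partial_a\partial_b\Pi$ agrees with $\Theta_U$ near the support of $Z$. Since every $\phi_j'$ has mean zero,
$$
\|\phi_{jl}*\partial_a\partial_b\Pi\|_1\le C2^{(1-\nu)(j+l)}e^{-4\kappa\lambda}. \tag{10}
$$
Finally,
$$
\int Z\,d\Theta_U=\sum_{j,l}\int(\phi_{jl}*Z)(\phi_{jl}*\partial_a\partial_b\Pi).
$$
The product of (9) and (10) is summable because $2\alpha+\nu>1$. ∎

For $K\in\mathcal K_{n+2}$, define the renormalised trace
$$
\operatorname{Tr}_\lambda K=\frac12\iint K(\cdot,w,w')\,Q_\lambda(w-w')\,dw\,dw'+\frac{\dot\gamma_\lambda}2\int[K](\cdot,w)\,dw .
$$

**Lemma 9.** *Let $\zeta$ be a centred Gaussian field with covariance $Q_\lambda$. For deterministic $K$,*
$$
\Big(\mathbb E\Big\|\int K(\cdot,w)\zeta(w)\,dw\Big\|_{\mathcal K_n}^2\Big)^{1/2}\le Cg\,e^{-2\kappa\lambda}\|K\|_{\mathcal K_{n+1}},
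$$
$$
\|\operatorname{Tr}_\lambda K\|_{\mathcal K_n}\le Cg^2e^{-4\kappa\lambda}\|K\|_{\mathcal K_{n+2}} .
$$

*Proof.* For $\varphi\in E_2$, apply Lemma 8 to $\varphi\otimes\varphi$ and sum over $U$. This shows that the increment of $\mathcal J_\zeta\varphi$ over $R$ is Gaussian with standard deviation at most $Cge^{-2\kappa\lambda}\|\varphi\||R|^{1/4}$. Summing $p$-th moments over dyadic rectangles and using (5),
$$
\mathbb E\|\mathcal J_\zeta\varphi\|^p\le C\big(ge^{-2\kappa\lambda}\|\varphi\|\big)^p .
$$
The proof of Lemma 4, with the random version of (E2), gives the first bound.

For $\varphi\in E_4$, let $\mathcal J_U\varphi(y,y')$ be the integral in Lemma 8 with $R=[0,y_1]\times[0,y_2]$ and $R'=[0,y_1']\times[0,y_2']$. It vanishes when a coordinate is zero, and its fourfold increments are the integrals of Lemma 8 for general $R,R'$. So $\mathcal J_U$ maps $E_4$ into $C^{1/4}_{\rm mix}\subset E_4$ with norm at most $Cg^2e^{-4\kappa\lambda}$.

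Fix a chamber of $z_0,\dots,z_n$, and cut the square into rectangles as in Lemma 4. The conditions $w\in R$, $w'\in R'$ and $w-w'\in U$ determine a chamber. Choose an extension of $K$ from it, taking zero if it is empty, and pair this extension with $\Theta_U$ as in Lemma 8. The sum over $R,R',U$ equals $2\operatorname{Tr}_\lambda K$: the Dirac masses contribute only when $R=R'$, where they produce $[K]$. Each term is an alternating sum of values of $\mathcal J_U$ at corners, so (E2) and (E3) give the second bound. ∎

## 6. Proof of Theorem 1(i)

We use the following standard inequality (see [NVW, §4]). Let $\mathcal X$ be a separable 2-uniformly smooth Banach space and $W$ a cylindrical Wiener process. For predictable $\Phi$ and $q\ge2$,
$$
\mathbb E\sup_\lambda\Big\|\int_0^\lambda\Phi\,dW\Big\|_{\mathcal X}^q\le C\,\mathbb E\Big(\int_0^\infty\|\Phi_\mu\|_{\rm rad}^2\,d\mu\Big)^{q/2}. \tag{11}
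$$
Here $\|\Phi\|_{\rm rad}^2$ is the second moment of the norm of the image under $\Phi$ of a standard cylindrical Gaussian. The constant depends only on $q$ and the smoothness constant of $\mathcal X$. Each $\mathcal K_n$ is a quotient of a closed subspace of $\ell^p$, so (11) applies to it with a constant independent of the cells.

Assume for now that $f$ and the $\sigma_i$ are bounded with all their derivatives. Drive (6) by
$$
\eta^i_\lambda=X^i_\lambda,\qquad\eta_\lambda^\circ=-\gamma_\lambda+c,\qquad\eta^{\rm dr}_\lambda=1,
$$
with the other inputs zero. The constant $c\in[-1,1]$ accommodates the $o(1)$ perturbation in the theorem. Write $K_n(\lambda)$ for the resulting kernels. By Lemma 5 they are continuous adapted processes.

Apply Itô's formula in the Hilbert space $L^2(\Delta)$ at a fixed configuration. The drift of $\eta^\circ$ contributes $-\dot\gamma_\lambda\int K_{n+1}^{\dots\circ}$. By Lemma 7, this is precisely the jump term of the renormalised trace. Thus
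$$
dK_n=\sum_{i=1}^k\int K_{n+1}^{\dots i}(\cdot,w)\,dX^i_\lambda(w)\,dw+\sum_{i=1}^k\operatorname{Tr}_\lambda K_{n+2}^{\dots ii}\,d\lambda . \tag{12}
$$
By Lemma 9, both integrals exist in $\mathcal K_n$. Countably many point evaluations separate the elements of $\mathcal K_n$, so (12) holds in that space.

**Proposition 10.** *Let $m\ge2+4/\kappa$ be an integer, $B\ge1$ and $q\ge2$. For $\lambda_0\ge0$ put $\mathcal E=\{\max_{n\le2m}\|K_n(\lambda_0)\|\le B\}$. Then, for $0<\theta\le1$,*
$$
\mathbb P\Big(\mathcal E\cap\Big\{\sup_{\lambda\ge\lambda_0}\max_{n\le m}\|K_n(\lambda)-K_n(\lambda_0)\|\ge\theta\Big\}\Big)\le C\Big(\frac{g\,e^{-\kappa\lambda_0}}\theta\Big)^q,
$$
*with $C$ independent of $\varepsilon,\ell,\lambda_0,\theta,v$ and $c$.*

*Proof.* On $\mathcal E$, let $\tau$ be the first $\lambda\ge\lambda_0$ at which $\max_{n\le m}\|K_n(\lambda)-K_n(\lambda_0)\|=1$. Off $\mathcal E$, let $\tau=\lambda_0$. Put
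$$
M_n(\lambda)=\big\|\mathbf1_{\lambda<\tau}\|K_n(\lambda)\|\big\|_{L^q(\Omega)},\qquad N_n(\lambda)=\Big\|\sup_{\lambda_0\le\mu\le\lambda}\|K_n(\mu\wedge\tau)-K_n(\lambda_0)\|\Big\|_{L^q(\Omega)} .
$$
Then $M_n\le B+N_n$. By (11), (12), Lemma 9 and Minkowski's inequality,
$$
N_n(\lambda)\le Cg\Big(\int_{\lambda_0}^\lambda e^{-4\kappa\mu}M_{n+1}(\mu)^2\,d\mu\Big)^{1/2}+Cg\int_{\lambda_0}^\lambda e^{-4\kappa\mu}M_{n+2}(\mu)\,d\mu . \tag{13}
$$
We claim that
$$
M_n(\lambda)\le Ce^{\kappa(n-m)_+\lambda}\qquad(0\le n\le2m-1). \tag{14}
$$
Before time $\tau$, the kernels of order at most $m$ are bounded by $B+1$. By (3) and Gaussianity, $\|\eta_\lambda\|_{L^2}$ is $O(e^{4\lambda})$ in $L^q(\Omega)$. Lemma 6 therefore gives $M_n\le Ce^{4\lambda}$ for $n\le2m-1$. Since $\kappa(m-2)\ge4$, this proves (14) for $n=2m-2$ and $n=2m-1$.

If (14) holds for $n+1$ and $n+2$, then (13) gives
$$
N_n(\lambda)\le Cg\,e^{-\kappa\lambda_0}e^{\kappa(n-m)_+\lambda},
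$$
and (14) follows for $n$. By descending induction we obtain $N_n(\infty)\le Cge^{-\kappa\lambda_0}$ for every $n\le m$. Since $\theta\le1$, Markov's inequality for the stopped processes finishes the proof. ∎

**Convergence on one triangle.** Let $\Delta=\{0<a<b<\ell\}$ and fix $m$ as above. Write $K_n^\varepsilon(\lambda)$ for the kernels with mollification parameter $\varepsilon$. For $\varepsilon=0$ use the data $v$ and $c=0$. For $\varepsilon>0$ use the possibly perturbed data and constant. By Lemma 5, for each $\varepsilon>0$ we have $K_0^\varepsilon(\lambda)\to u_\varepsilon$ in probability as $\lambda\to\infty$.

The kernels $K_n^0(0)$, $n\le4m$, are deterministic and bounded by some $B_0$ independent of $\ell$. Proposition 10, with $2m$ in place of $m$ and $\lambda_0=0$, shows that the event
$$
\Gamma=\Big\{\sup_{\lambda\ge0}\max_{n\le2m}\|K_n^0(\lambda)-K_n^0(0)\|<1\Big\}
$$
satisfies
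$$
\mathbb P(\Gamma^c)\le C_q\,g^q\qquad\text{for all }q\ge2. \tag{15}
$$

Fix $\lambda_0$. As $\varepsilon\to0$, the inputs at time $\lambda_0$ converge in $L^2(\Omega\times\Delta)$, so $K_n^\varepsilon(\lambda_0)\to K_n^0(\lambda_0)$ in probability. Proposition 10 with $B=B_0+2$ gives
$$
\limsup_{\varepsilon\to0}\mathbb P\Big(\Gamma\cap\Big\{\sup_{\lambda\ge\lambda_0}\|K_0^\varepsilon(\lambda)-K_0^0(\lambda_0)\|\ge2\theta\Big\}\Big)\le C\theta^{-q}e^{-q\kappa\lambda_0},
$$
and the same bound holds at $\varepsilon=0$. Let $\lambda_0\to\infty$. It follows that on $\Gamma$, $K_0^0(\lambda)$ converges to some $u\in\mathcal K_0$, and $u_\varepsilon\to u$ in probability. Neither $\Gamma$ nor $u$ involves $\rho$ or the perturbations. By (E1), the convergence holds in $C^\alpha(\bar\Delta)$.

**Unbounded coefficients.** On $\Gamma$ we have $\|u-K_0^0(0)\|_\infty\le C_*$, where the embedding constant $C_*$ does not depend on the coefficients. Also $\|K_0^0(0)-v\|_\infty\le\ell^2\|f\|_\infty$. Given general smooth coefficients, cut them off outside the ball of radius $\|v\|_{L^\infty([0,1]^2)}+C_*+2$. For small $\ell$, the probability that $\Gamma$ occurs and $u_\varepsilon$ leaves this ball tends to zero. So the conclusion holds for the original equation.

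**Measurability and patching.** Put $\Gamma'=\{\mathbb P(\Gamma\mid\xi)>0\}$. This event is $\xi$-measurable and contains $\Gamma$ almost surely. On $\sigma(\xi)$, the measures $\mathbb P(\cdot\cap\Gamma)$ and $\mathbb P(\cdot\cap\Gamma')$ are equivalent. As all the $u_\varepsilon$ are $\xi$-measurable, they converge in probability on $\Gamma'$ to a common $\xi$-measurable limit.

For small dyadic $\ell$, cover $[0,\ell/8]\times[-L,L]$ by $O(\ell^{-1})$ translates of $\bar\Delta$ at spacing $\ell/4$. The estimates are uniform over these translates, and the limits agree on overlaps. Let $T=\ell/8$ for the largest such $\ell$ for which all the corresponding events $\Gamma'$ occur. By (15),
$$
\mathbb P(T<\ell/8)\le C_q\,\ell^{\,q(1/2-2\alpha)-1}
$$
for every $q$. This proves Theorem 1(i). ∎

*Remark.* The argument on one cell applies equally when $\Delta$ is a square. It then solves locally the two-parameter differential equation driven by a fractional Brownian sheet with $H_\pm>1/4$, with data on two characteristics.

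## 7. Proof of Theorem 1(ii)

After adding a constant coordinate to $u$, we may assume that the nonconstant fields are linear, $F_\iota(u)=A_\iota u$. We work on the triangle $\{0<a<b<1\}$. A larger triangle only changes the constants, since Lemma 3 holds for every cutoff.

All trees with nonzero amplitude are now chains. In equation (12) for $G(z,w)$, the two kernels on the right are
$$
G(z,y)A_iG(y,w)\qquad\text{and}\qquad G(z,y)A_iG(y,y')A_iG(y',w)+(y\leftrightarrow y').
$$
In the equation for $u$, the last factor $G(\cdot,w)$ is replaced by $u$.

Divide the triangle into cells by a grid of dyadic mesh $\ell$. Give the cell $\mathsf c$ with $a$-index $i$ and $b$-index $j$ the height $|\mathsf c|=j-i\ge0$. Call the restrictions $G_{\mathsf c\mathsf c'}$ and $u_{\mathsf c}$ *blocks*, of degrees $|\mathsf c|-|\mathsf c'|$ and $|\mathsf c|+1$ respectively. By causality, nonzero blocks have nonnegative degree, and the only ones of degree zero are the $G_{\mathsf c\mathsf c}$.

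Split the integrals in (12) over cells. In the equation for a block of degree $n$, each term involves a product of two or three blocks whose degrees sum to $n$. A factor of degree $n$ forces the other factors to be diagonal blocks of degree zero, and there are $O(1)$ such terms. In each of the remaining $O(\ell^{-4})$ terms, every factor has degree less than $n$.

Take $\varepsilon=0$. By Lemma 5 on the whole triangle, all blocks at $\lambda=0$ have norm at most $B_0/2$, for some $B_0\ge1$ independent of $\ell$. Set $B_n=\ell^{-4}B_{n-1}^3$. Stop at the first time $\tau$ at which some block, of degree $n$ say, has moved by $B_n/2$.

By (11) and Lemma 9, the maximal displacement before $\tau$ of a block of degree $n$ has $L^q(\Omega)$ norm at most
$$
Cg\,(B_0^2B_n+\ell^{-4}B_{n-1}^3)\le C'gB_n,
$$
where the second term is absent for $n=0$. The constant $C'$ is independent of $n$ and $\ell$. A union bound over the $O(\ell^{-4})$ blocks gives $\mathbb P(\tau<\infty)\le C_q\ell^{-4}g^q$. For large $q$, this tends to zero with $\ell$.

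Now fix $\ell$ and put $\Gamma=\{\tau=\infty\}$. For every $\varepsilon$, the blocks satisfy a finite closed system of equations. Stop this system when a block has moved by $1$ from its value at $\lambda_0$. Then (11) and Lemma 9 directly give the estimate of Proposition 10 for the blocks, with a constant depending on $\ell$ and on their bound at $\lambda_0$.

The argument following (15) now shows that on $\Gamma$, $u_\varepsilon$ converges in probability in $C^\alpha$ on each cell, with a limit independent of $\rho$ and of the perturbations. As the $u_\varepsilon$ are continuous, they converge in $C^\alpha$ on the triangle. Since $\mathbb P(\Gamma)\to1$ as $\ell\to0$, the proof is complete. ∎

## 8. Proof of Theorem 2

In case (B), assume by symmetry that $H_-\le1/4$. The pairing in the theorem equals $\int\varphi\,u^1_\varepsilon\xi^2_\varepsilon$. Conditionally on $\xi^1$, it is centred Gaussian with variance
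$$
\mathcal V_\varepsilon=c\int|\widehat{\varphi u^1_\varepsilon}(\omega)|^2\,|\hat\rho(\varepsilon\omega)|^2S(\omega)\,d\omega .
$$
It suffices to show that $\mathcal V_\varepsilon\to\infty$ in probability. Since $\mathcal V_\varepsilon$ is the squared Hilbert norm of a centred Gaussian vector, diagonalising its covariance gives $\mathbb Ee^{-\mathcal V_\varepsilon}\le(1+2\mathbb E\mathcal V_\varepsilon)^{-1/2}$. So it suffices to show that $\mathbb E\mathcal V_\varepsilon\to\infty$.

By Duhamel's formula, $\widehat{\varphi u^1_\varepsilon}(\omega)=c\int\Phi_\omega\,\xi^1_\varepsilon$, where
$$
\Phi_\omega(a',b')=\mathbf1_{a'<b'}\iint_{a<a',\ b>b'}\varphi(a,b)\,e^{-i(\omega_-a+\omega_+b)}\,da\,db .
$$
These functions are supported in a fixed compact set. By Fatou's lemma,
$$
\liminf_{\varepsilon\to0}\mathbb E\mathcal V_\varepsilon\ge c\iint|\hat\Phi_\omega(\omega')|^2S(\omega)S(\omega')\,d\omega\,d\omega' .
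$$
Integrating by parts twice in $a$, we find
$$
\hat\Phi_\omega(\omega')=\frac i{\omega_-}\iiint_{a'<b'<b}\varphi(a',b)\,e^{-i[(\omega_-+\omega_-')a'+\omega_+b+\omega_+'b']}\,da'\,db'\,db+O(\omega_-^{-2}).
$$
The triple integral is positive when the three frequencies in the exponent vanish. So for small $\delta$ and large $\omega_-$, we have $|\hat\Phi_\omega(\omega')|\ge c/\omega_-$ on the region
$$
|\omega_-+\omega_-'|\le\delta,\qquad\delta/2\le\omega_+,\omega_+'\le\delta .
$$
On this region, $S(\omega)S(\omega')$ is comparable to $\omega_-^{4-4(H_0+H_1)}$ in case (A), and to $\omega_-^{2-4H_-}$ in case (B). In both cases it is at least $c\,\omega_-$. The integral therefore dominates $c\int^\infty d\omega_-/\omega_-=\infty$. ∎

## 9. Identification for white noise

For white noise, a direct martingale argument is available and identifies the limit. This consistency check is in the spirit of [Ha, FN].

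**Proposition 11.** *Let $\xi$ be standard space-time white noise, let $f,\sigma_i$ be bounded with all their derivatives, and let $\rho$ be supported in the unit disc. Then $u_\varepsilon(z)\to u(z)$ in $L^2(\Omega)$, locally uniformly on $[0,\infty)\times\mathbb R$, where $u$ is the Walsh solution of (1) with drift $f+\frac18\sum_iD\sigma_i\,\sigma_i$.*

*Proof.* Here we integrate with respect to $dt\,dx$ and sum over repeated indices. The symbol $O(\cdot)$ refers to every $L^q(\Omega)$, locally uniformly. Let $\beta$ be the integral of $C_\varepsilon$ over the backward light cone, which does not depend on $\varepsilon$. The definition of $c_\varepsilon$ gives $c_\varepsilon\to\beta/2-1/8$.

Let $\Lambda(y)$ be the backward cone of $y$ in $\{t>0\}$, and let $\Lambda_\varepsilon(y)$ be its tip of height $2\varepsilon$. Define $\tilde u(y)$ by removing the tip from Duhamel's formula for $u_\varepsilon(y)$. Then $\tilde u(y)$ depends only on the noise before time $t_y-\varepsilon$. Since $\xi_\varepsilon=O(\varepsilon^{-1})$, we have $u_\varepsilon-\tilde u=O(\varepsilon)$. Taylor's formula gives
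$$
\sigma_i(u_\varepsilon)\xi^i_\varepsilon=\sigma_i(\tilde u)\xi^i_\varepsilon+Z_\varepsilon+O(\varepsilon),\qquad Z_\varepsilon(y)=\tfrac12\,\xi^i_\varepsilon(y)D\sigma_i(\tilde u(y))\int_{\Lambda_\varepsilon(y)}\sigma_j(u_\varepsilon)\xi^j_\varepsilon=O(1).
$$
The integral of the first term over a set $D$ is a Walsh integral with the adapted integrand $\rho_\varepsilon(-\,\cdot)*(\mathbf1_D\sigma_i(\tilde u))$. It is therefore $O(|D|^{1/2})$. Consequently $u_\varepsilon(z)-u_\varepsilon(z')=O(|z-z'|^{1/4})$, and
$$
Z_\varepsilon=(D\sigma_i\,\sigma_j)(u_\varepsilon)\,Y^{ij}+O(\varepsilon^{1/4}),\qquad Y^{ij}(y)=\tfrac12\,\xi^i_\varepsilon(y)\int_{\Lambda_\varepsilon(y)}\xi^j_\varepsilon .
$$
The field $Y^{ij}$ is $O(1)$, has range of dependence at most $C\varepsilon$, and has mean $\delta_{ij}\beta/2$ for $t_y>2\varepsilon$. Freezing $u_\varepsilon$ on squares of side $\sqrt\varepsilon$, we may replace $Y^{ij}$ by this mean in the Duhamel integral, with an error that tends to zero in $L^2(\Omega)$. Subtracting the equation for $u$ and using the Itô isometry, we obtain
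$$
\mathbb E|u_\varepsilon(z)-u(z)|^2\le o(1)+C\int_{\Lambda(z)}\mathbb E|u_\varepsilon-u|^2 .
$$
Gronwall's lemma concludes the proof. ∎

## References

[BG] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).

[BJQ] R. Balan, M. Jolis, L. Quer-Sardanyons, *SPDEs with affine multiplicative fractional noise in space with index $1/4<H<1/2$*, Electron. J. Probab. 20 (2015).

[CDST] X. Chen, A. Deya, J. Song, S. Tindel, *Solving the hyperbolic Anderson model 1: Skorohod setting*, arXiv:2112.04954; *Hyperbolic Anderson model 2: Strichartz estimates and Stratonovich setting*, arXiv:2205.15773.

[CG] K. Chouk, M. Gubinelli, *Rough sheets*, arXiv:1406.7748.

[Ch1] X. Chen, *Time-dependency in hyperbolic Anderson model: Stratonovich regime*, arXiv:2510.01412.

[Ch2] L. Chen, *Stratonovich waves driven by space-time Gaussian noise*, arXiv:2611.23014.

[CLO] A. Chapouto, J. Li, T. Oh, *Fourier restriction norm method adapted to controlled paths: stochastic wave equations*, arXiv:2607.07618.

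[CQ] L. Coutin, Z. Qian, *Stochastic analysis, rough path analysis and fractional Brownian motions*, Probab. Theory Related Fields 122 (2002).

[De] A. Deya, *On ill-posedness of nonlinear stochastic wave equations driven by rough noise*, Stochastic Process. Appl. 150 (2022).

[Du] P. Duch, *Flow equation approach to singular stochastic PDEs*, arXiv:2109.11380.

[FN] C. Florit, D. Nualart, *Diffusion approximation for hyperbolic stochastic differential equations*, Stochastic Process. Appl. 65 (1996).

[Ha] B. Hajek, *Stochastic equations of hyperbolic type and a two-parameter Stratonovich calculus*, Ann. Probab. 10 (1982).

[HP] M. Hairer, É. Pardoux, *A Wong–Zakai theorem for stochastic PDEs*, arXiv:1409.3138.

[HT] Y. Hakiki, S. Tindel, *On Itô–Stratonovich formula for rough sheets*, arXiv:2606.20908.

[LHW] S. Liu, Y. Hu, X. Wang, *Nonlinear stochastic wave equation driven by rough noise*, J. Differential Equations 331 (2022).

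[NVW] J. van Neerven, M. Veraar, L. Weis, *Stochastic integration in Banach spaces – a survey*, in Stochastic Analysis: A Series of Lectures, Birkhäuser (2015).

[QT] L. Quer-Sardanyons, S. Tindel, *The 1-d stochastic wave equation driven by a fractional Brownian motion*, arXiv preprint (2006); published version in Stochastic Process. Appl. 117 (2007).

[Wa] J. B. Walsh, *An introduction to stochastic partial differential equations*, Lecture Notes in Math. 1180 (1986).
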